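\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Measure equivalence superrigidity of random groups\\ at every density $0<d<1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
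We prove that a random group $G$ in Gromov's density model is superrigid for measure equivalence at every density $0<d<1/2$: up to a finite kernel, the only countable groups measure equivalent to $G$ are its subgroups of finite index. More strongly, every measurable embedding of $G$ into itself is trivial. No integrability is assumed.

It follows that a finite-index subgroup of $G$ embeds in $G$ only by conjugation, that $G$ is graphically discrete, as conjectured by Margolis, Shepherd, Stark and Woodhouse, and that all free weakly mixing actions of $G$ are W$^*$-superrigid.
\end{abstract}

\section*{Statements}

Fix $m\geq 2$ and put $q=2m-1$. A random group at density $d$ and length $\ell$, in the sense of Gromov~\cite{Gro93}, is a group
\[
G=\langle\, a_1,\ldots,a_m\mid r_1,\ldots,r_N\,\rangle,\qquad N=\lfloor q^{d\ell}\rfloor,
\]
whose relators are independent and uniform among the cyclically reduced words of length $\ell$. An event has \emph{overwhelming probability} if its probability tends to $1$ as $\ell\to\infty$, with $m$ and $d$ fixed. For $d>1/2$ the group collapses. Below this density its basic geometry is known from~\cite{Gro93,Oll04,Oll07}; see also~\cite{OW11}.

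\begin{thm}[Gromov, Ollivier]\label{basic}
Let $d<1/2$ and $\eps>0$. With overwhelming probability, $G$ is torsion-free and non-elementary hyperbolic, its Cayley complex $X$ is contractible, and $\abs{\partial D}\geq(1-2d-\eps)\ell\abs{D}$ for all reduced van Kampen diagrams $D$. The hyperbolicity constant is at most $C\ell$, where $C$ depends only on $d$.
\end{thm}

These groups change a great deal as $d$ grows. For $d<1/6$ they are virtually special~\cite{OW11,Ago13}, and so have many finite-index subgroups which split. Property~(T) fails for $d<1/4$~\cite{Ash22} and holds for $d>1/4$~\cite{Opp26}.

One nevertheless expects a random group to have no symmetry beyond the obvious ones, whatever the density. Isomorphism rigidity theorems for generic presentations with a fixed number of relators are proved in~\cite{KSS06,Kap26}. At positive density $G$ does not split~\cite{DGP11}, so that $\mathrm{Out}(G)$ is finite. Such results do not control the symmetries which appear only in a finite-index subgroup, or in a locally compact group containing $G$ as a lattice. Margolis, Shepherd, Stark and Woodhouse~\cite{MSSW23} conjecture that random groups are \emph{graphically discrete}: if $G$ acts geometrically on a connected locally finite graph, then the automorphism group of the graph is compact-by-discrete.

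All these symmetries are instances of \emph{measure equivalence}, also introduced in~\cite{Gro93}. Two countable groups are measure equivalent if they have commuting measure-preserving actions on a non-zero standard $\sigma$-finite measure space, called a \emph{coupling}, each with a fundamental domain of finite measure. If only one of the two domains is required to have finite measure, one speaks of a \emph{measurable embedding}. The obvious coupling of $G$ with itself is $G$, with left and right translations. Our main result is that every other one factors onto it.

\begin{thm}\label{main}
Let $0<d<1/2$. With overwhelming probability, a random group $G$ at density $d$ has the following property.

Let $G\times G$ act on a standard $\sigma$-finite measure space $\Omega$, preserving the measure. Suppose that both factors have measurable fundamental domains, at least one of which has finite measure. Then there is an essentially unique measurable map $\Phi\colon\Omega\to G$ such that, almost everywhere,
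\[
\Phi((g,h)x)=g\,\Phi(x)\,h^{-1}.
\]
\end{thm}

In particular $G$ is \emph{taut} in the sense of Bader, Furman and Sauer~\cite{BFS13}. In the three corollaries below, $G$ is any group satisfying the conclusions of Theorems~\ref{basic} and~\ref{main}. They thus hold with overwhelming probability at every density $0<d<1/2$.

\begin{cor}\label{corme}
Every countable group measure equivalent to $G$ maps onto a finite-index subgroup of $G$ with finite kernel.
\end{cor}

\begin{cor}\label{corcomm}
Every injective homomorphism from a finite-index subgroup of $G$ to $G$ is a conjugation; in particular $G$ is its own abstract commensurator. Every second countable locally compact group containing $G$ as a lattice has the form $K\rtimes G$ with $K$ compact. The automorphism group of the unlabelled Cayley graph of $G$ for any finite generating set is exactly $G$.
\end{cor}

This proves the conjecture of~\cite{MSSW23} in the density model.

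\begin{cor}\label{corw}
Let $G$ act freely on a standard probability space $S$, preserving the measure, with all finite-index subgroups acting ergodically. Let $\Lambda\curvearrowright S'$ be any free ergodic probability-measure-preserving action of a countable group. If $L^\infty(S)\rtimes G\simeq L^\infty(S')\rtimes\Lambda$, in particular if the actions are orbit equivalent, then $\Lambda\simeq G$ and the actions are conjugate.
\end{cor}

Rigidity for measure equivalence was discovered by Furman for higher rank lattices~\cite{Fur99}. The strong form in Corollary~\ref{corme} is known for instance for mapping class groups~\cite{Kid10} and $\mathrm{Out}(F_n)$, $n\geq3$~\cite{GH21}. The latter proofs recognize subgroups with large normalizers, of which a hyperbolic group has none. Real hyperbolic lattices are treated in~\cite{BFS13} under an integrability assumption. We do not prove quasi-isometric rigidity: an invariant measure is essential to our argument.

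\bigskip

Here is the plan. A coupling provides a random map $\psi$ between the vertices of two copies of $X$, with no control on distances. We show that the probability that $\psi$ fails to respect labels can always be halved. Mark $k$ points on a cell $\sigma$, join their images by suitable paths, and fill the resulting polygon. The filling has bounded area, however far apart the images are. A dimension count shows that it usually contains a cell $\sigma'$ which occurs in few other fillings. A spectral gap shows that its boundary can be predicted from short arcs of $\sigma$. An isoperimetric count, which works precisely for $d<1/2$, puts almost all edges of $\sigma'$ among the predicted ones. But one random relator cannot be predicted from short arcs of another. So $\sigma'$ bears the same relator as $\sigma$, and this tells us how to correct $\psi$.

Fillings of bounded area go back to the Gromov--Thurston proof of Mostow rigidity, as in~\cite{BFS13}. Our paths are an integer-valued random version of Mineyev's bicombing~\cite{Min01}, which Lazarovich~\cite{Laz23} applied to finite-index subgroups; we need constants independent of $\ell$. Lemma~\ref{count} is a counting form of Odrzyg\'o\'zd\'z's non-planar isoperimetric inequality~\cite{Odr21}, proved by the method of~\cite{Oll04}. Closed subcomplexes are modelled on the closed sets of Shelah--Spencer~\cite{SS88} and Hrushovski~\cite{Hru93}. Bounds on parallel geodesics, related to Lemma~\ref{convex}, appear for restricted densities in~\cite{GM21,Tsa24}.

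\section*{Small subcomplexes of the Cayley complex}

From now on $0<d<1/2$, we put $c_0=(1-2d)/2$, and $G$ satisfies Theorem~\ref{basic} with $\eps=c_0$. So the girth of $X$ is at least $c_0\ell$. Every integral $1$-cycle $z$ bounds a unique $2$-chain, its \emph{filling}, of $L^1$ norm at most $\norm{z}_1/(c_0\ell)$. The same holds modulo~$2$.

``Cell'' means $2$-cell, and $\abs{Z}$ is the number of cells of a complex $Z$. A cell has a \emph{label}, which is one of the relators, and $\ell$ \emph{positions} on its boundary, one for each letter. Its boundary need not be embedded. ``Bounded'' means bounded independently of $\ell$, and ``polynomial'' means at most $\ell^{O(1)}$. All estimates are for large $\ell$.

\paragraph{Counting subcomplexes.}
A subcomplex of $X$ has \emph{complexity} at most $M$ if it is a union of at most $M$ cells and $M$ reduced paths of length between $0$ and $\ell$. We call it bounded if its complexity is bounded.

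A reduced path shorter than $c_0\ell/2$ is determined by its endpoints, and two such paths have connected intersection. Cut all paths and cell boundaries into pieces of this length. We see that bounded complexes have polynomially many combinatorial types, and that each has polynomially many bounded subcomplexes. Also, the positions at which a cell $\tau$ runs along a bounded complex $Z$ form boundedly many intervals.

A \emph{pattern} is a partial map from positions to letters. The restriction of the label of $\tau$ to the positions just mentioned is a pattern \emph{printed by $Z$}. By the above, a bounded complex prints polynomially many patterns as $\tau$ varies.

For $\eta\geq0$ put
\[
\Delta_\eta(Z)=\#\{\text{edges of }Z\}-(1-d-\eta)\,\ell\abs{Z}.
\]

\begin{lem}\label{count}
Fix $M$ and $\eps>0$. With overwhelming probability, for every real $s$, the connected subcomplexes of complexity at most $M$ with $\Delta_0\leq s$ form at most $q^{s+\eps\ell}$ orbits under $G$.
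\end{lem}

\begin{proof}
Fix a combinatorial type $Z$. We include in it the numbering of positions on each cell and the partition of cells according to labels. Number the labels $1,\ldots,n$ so that their multiplicities satisfy $m_1\geq\cdots\geq m_n>m_{n+1}=0$, and order the pairs (label, position) lexicographically. Distinct cells with the same label cannot have the same edge at the same position. So each edge lying on a cell has a unique \emph{owner}, the cell which reads it with the smallest pair.

Let $o_i$ be the least number of edges owned by a cell of label $i$, and let $S_i=\sum_{h\leq i}(o_h-(1-d)\ell)$. On a cell realizing $o_i$, all but $o_i$ letters are prescribed by earlier letters. The expected number of $i$-tuples of distinct relators obeying the first $i$ sets of prescriptions is thus at most $2^iq^{S_i}$. Fix $\eps'>0$. By Markov's inequality, with overwhelming probability this number is at most $q^{S_i+\eps'\ell}$ for all types and all $i$.

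If the type occurs, then $S_i\geq-\eps'\ell$ for all $i$. Let $f$ be the number of edges lying on no cell. Then
\[
\Delta_0(Z)\geq f+\sum_i(m_i-m_{i+1})S_i\geq f+S_n-M\eps'\ell .
\]
There are $O(q^{f+S_n+\eps'\ell})$ labellings of $Z$, and a labelling determines the orbit. Take $\eps'=\eps/(M+2)$ and sum over types.
\end{proof}

By a diagonal argument we may assume Lemma~\ref{count} with $M=M(\ell)\to\infty$ and $\eps=1/M(\ell)$. Complexes of complexity at most $M(\ell)$ are called \emph{small}. A small connected complex has $\Delta_0\geq-o(\ell)$. Hence for fixed $\eta>0$ and all small $Z$,
\begin{equation}\label{positive}
\Delta_\eta(Z)\geq\eta\ell\abs{Z}/2 .
\end{equation}
Say that $Z$ is \emph{$\eta$-closed} if $\Delta_\eta(U)\geq\Delta_\eta(Z)$ for all small $U\supset Z$. Minimizing $\Delta_\eta$, we can enlarge any bounded complex with $t$ edges to an $\eta$-closed one by adding at most $2t/(\eta\ell)$ cells. By~\eqref{positive} this preserves connectedness.

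\begin{lem}\label{extend}
Fix $\eta>0$ and $M$, and let $Z$ be bounded and $\eta$-closed. There are at most $q^{s+o(\ell)}$ complexes $U\supset Z$ of complexity at most $M$, all of whose components meet $Z$, such that $\Delta_\eta(U)\leq\Delta_\eta(Z)+s$.
\end{lem}

\begin{proof}
Let $A$ be their number and fix $n$. We have $\Delta_\eta(U\cup U')=\Delta_\eta(U)+\Delta_\eta(U')-\Delta_\eta(U\cap U')$ and $Z$ is closed. So the union of $n$ of them has $\Delta_0\leq\Delta_\eta\leq\Delta_\eta(Z)+ns$. Each component of the union meets $Z$, hence is determined by its orbit up to polynomially many choices. Each union comes from polynomially many $n$-tuples. Lemma~\ref{count}, applied to the components, gives $A^n\leq q^{\Delta_\eta(Z)+ns+o(\ell)}$. Now $\Delta_\eta(Z)=O(\ell)$ and $n$ is arbitrary.
\end{proof}

\paragraph{Geodesics and triangles.}
Let $Z$ be a bounded complex. Let $c$ and $c'$ be $1$-chains modulo $2$ with the same boundary $u+w$, where $c'\subset Z$ and $\abs{c}\leq\dist(u,w)+E=O(\ell)$. Let $Y$ be the set of cells of the filling of $c+c'$ which are not in $Z$, and let $\nu$ be the number of edges of $Y$ not in $Z$. Then $Y$ is bounded and
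\begin{equation}\label{half}
2\nu\leq\ell\abs{Y}+E .
\end{equation}
Indeed $\partial Y=c_{\mathrm{out}}+\zeta$, where $c_{\mathrm{out}}$ is the part of $c$ outside $Z$ and $\zeta\subset Z$. The chain $c+\partial Y$ joins $u$ to $w$, so $\abs{\zeta}\geq\abs{c_{\mathrm{out}}}-E$. The edges of $Y$ outside $Z\cup c_{\mathrm{out}}$ are read at least twice by $Y$. So $\ell\abs{Y}\geq2\nu-\abs{c_{\mathrm{out}}}+\abs{\zeta}$.

\begin{lem}\label{convex}
Let $Z$ be bounded, connected and $\eta$-closed, with $\eta\leq c_0/2$. A geodesic of length $O(\ell)$ with endpoints at distance at most $E=O(\ell)$ from $Z$ lies in $Z$, except for an initial and a final segment of length at most $CE$. Here $C$ depends only on $d$.
\end{lem}

\begin{proof}
Extend the geodesic to $Z$ by shortest paths, and apply~\eqref{half} with $4E$ instead of $E$. Closedness gives $\nu\geq(1+c_0)\ell\abs{Y}/2$, whence $\abs{c_{\mathrm{out}}}\leq\nu\leq4E/c_0$. So at most $CE$ edges of the geodesic are outside $Z$. The case $E=0$ shows that $Z$ is convex, so that these edges are at the ends.
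\end{proof}

\begin{prop}\label{comb}
Attach independent uniform variables $U_p\in[0,1]$ to the vertices of $X$. There is a measurable equivariant rule which produces from them a path $\omega(x,y)$ between any two vertices, with the following properties. The path $\omega(y,x)$ is the reverse of $\omega(x,y)$. It is geodesic if $\dist(x,y)\leq\ell$. For all $x,y,z$, the $L^1$ norm of the filling of $\omega(x,y)+\omega(y,z)+\omega(z,x)$ exceeds $t$ with probability at most $Ce^{-t/C}$, where $C$ depends only on $d$.
\end{prop}

\begin{proof}
Take an integer hyperbolicity constant $\delta$ with $\ell\leq\delta\leq C\ell$. We choose a constant $D$, and then a much larger $R$, depending only on $d$. A vertex $p$ is a \emph{hub} if $U_p\leq1/\delta$. A triple $(a,p,a')$ is \emph{straight} if $a$ and $a'$ are at distance at least $R\delta$ from $p$, and $p$ lies on a geodesic with endpoints within $D\delta$ of $a$ and $a'$ respectively. A \emph{route} is a sequence $x=p_0,\ldots,p_n=y$ whose inner terms are hubs and whose consecutive triples are straight.

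In a straight triple the Gromov product $(a|a')_p$ is at most $2\delta$. By the usual lemma on broken geodesics in hyperbolic spaces, a route progresses monotonically along any geodesic $[x,y]$, stays within $C_1\delta$ of it with $C_1$ universal, and has length at most $2\dist(x,y)$. Take $D=10C_1+10$. There are finitely many routes from $x$ to $y$. Almost surely exactly one, the \emph{best}, maximizes the sum of $U_p$ over inner terms. Join its consecutive terms by geodesics to get $\omega(x,y)$. These geodesics can be chosen equivariantly and symmetrically, as $G$ is torsion-free. Only the last assertion needs proof.

Let $p\in[x,y]$ be at distance at least $10R\delta$ from both ends. Enlarge the segment of $[x,y]$ of radius $5R\delta$ about $p$ to a $(c_0/2)$-closed complex. Let $S_p$ be the set of its vertices within $3R\delta$ of $p$, so that $\#S_p\leq CR\delta$. A term of a route within $3R\delta$ of $p$ is the midpoint of a geodesic of length $2(R-D)\delta$ with endpoints within $2D\delta$ of the segment. By Lemma~\ref{convex} it belongs to $S_p$.

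Call $p$ a \emph{pivot} of $[x,y]$ if it is the only hub in $S_p$. This has probability at least $c/\delta$, with $c>0$ depending only on $d$. For $\delta$ consecutive vertices these events are disjoint, so one of them is a pivot with probability at least $c$. Stretches more than $6R\delta$ apart are independent.

The best route passes through every pivot $p$. Otherwise it has no term within $3R\delta$ of $p$, and we can insert $p$ between two consecutive terms. The triple centred at $p$ is straight thanks to $[x,y]$. The neighbouring triples stay straight, as we see by truncating their geodesics near $p$. This increases the sum.

Now consider a geodesic triangle $x,y,z$. Start $10R\delta$ before its centre and walk along $[x,z]$ towards $x$ until a pivot $p^*$ of $[x,z]$ is found. Go $10R\delta$ further, and walk on along $[x,y]$ until a pivot $p$ of $[x,y]$ is found. If either search fails put $p=x$. The distance from $p$ to the centre, divided by $\delta$, has an exponential tail.

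Suppose $p\neq x$. The best route from $x$ to $z$ passes through $p^*$, and up to $p^*$ it is close to $[x,y]$. The insertion argument shows that it also passes through $p$. In the two best routes from $x$ to $y$ and $z$, the terms next to $p$ are within $D\delta$ of $[x,y]$. So exchanging the parts from $x$ to $p$ gives two routes again. By uniqueness these parts coincide, and they cancel in our cycle. After doing this at the three corners, we are left with a cycle whose length divided by $\delta$ has an exponential tail. The isoperimetric inequality concludes.
\end{proof}

\paragraph{Arcs and windows.}
Fix integers $j,k$, with $k$ large in terms of $m$ and $d$, such that
\begin{equation}\label{dioph}
0\leq d-j/k\leq k^{-2}.
\end{equation}
This is clear for rational $d$; otherwise use every other convergent of the continued fraction. Put $b=\ell/k$. Mark integers $t_i$, $i\in\mathbb{Z}/k$, on the cycle $\mathbb{Z}/\ell$, with $\abs{t_i-ib}\leq2$, so that the lengths $b_i=t_{i+1}-t_i$ satisfy $b_1=b_0+1$.

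An \emph{arc of type $i$} is a reduced path of length $b_i$, tagged with the index $i$. A cell $\sigma$ has marked vertices $v_i(\sigma)$ and arcs $e_i(\sigma)$ from $v_i(\sigma)$ to $v_{i+1}(\sigma)$. The cells \emph{through} an arc $e$ of type $i$ are those with $e_i(\sigma)=e$. A \emph{window} is a reduced path made of $j$ arcs of consecutive types, so its length is at most $d\ell+4$. Each cell has $k$ windows, one of each type, but a window need not lie on a cell.

From now on $\eta=k^{-2}$. For a set $L$ of $O(\ell)$ edges and a small set $Y$ of cells put
\[
\Delta(Y/L)=\#\{\text{edges of $Y$ not in $L$}\}-(1-d-\eta)\,\ell\abs{Y}.
\]
This is submodular in $Y$. By~\eqref{positive} its minimizers have at most $2\#L/(\eta\ell)$ cells, and all their components meet $L$. So there is a largest minimizer, which we call $\hull(L)$. By minimality,
\begin{equation}\label{outside}
Y\cap\hull(L)=\varnothing\quad\Longrightarrow\quad\Delta(Y/L)\geq0 .
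\end{equation}
The hull increases with $L$. Indeed, if $L\subset L'$ have hulls $Y$ and $Y'$, then $\Delta(Y\cup Y'/L')-\Delta(Y'/L')\leq\Delta(Y/L)-\Delta(Y\cap Y'/L)\leq0$.

\begin{lem}\label{generic}
Let $L$ be the set of edges of a bounded complex and let $v$ be a vertex. There is a bounded set $\cK$ of cells such that $\hull(L\cup\gamma)\subset\cK$ for all but a proportion $o(1)$ of the reduced paths $\gamma$ from $v$ of any given length $t\leq\ell$.
\end{lem}

\begin{proof}
Let $\cK$ be the set of cells of a bounded $(\eta/2)$-closed complex $Z$ containing $L$ and $v$. If the inclusion fails, then $Y=\hull(Z\cup\gamma)\setminus\cK$ is non-empty and $\Delta(Y/Z\cup\gamma)\leq0$. Hence $\Delta_{\eta/2}(Z\cup\gamma\cup Y)\leq\Delta_{\eta/2}(Z)+t-\eta\ell/2$. By Lemma~\ref{extend} this happens for at most $q^{t-\eta\ell/2+o(\ell)}$ paths.
\end{proof}

A relator $r$ is \emph{regular} if the windows of its cells have empty hull, and no word of length $\lceil\sqrt\ell\,\rceil$ occurs twice in the pair of cyclic words $r,r^{-1}$. Put $\rho=\lfloor0.8\,d\ell\rfloor$.

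\begin{lem}\label{words}
Each of the following holds with overwhelming probability.
\begin{enumerate}
\item[(a)] Every reduced word of length $t\leq d\ell/2$ occurs at any given position in $(1+o(1))N/(2mq^{t-1})$ relators. Every pattern with $t\leq d\ell/2$ letters is matched by at most $4Nq^{-t}$ relators.
\item[(b)] Fix $\eps>0$, and then $\eps_1>0$ small enough. For every arc $e$, and every set containing a proportion at most $\eps_1$ of the windows of a given type containing $e$, a proportion at most $\eps$ of the cells through $e$ have a window in this set.
\item[(c)] At most $N/\ell^2$ relators are not regular.
\item[(d)] Fix $C$. Choose a point of $\mathbb{Z}/\ell$, and let $x(r),y(r)$ be the subwords of length $\rho$ of $r$ before and after it. Assign in any way a set $\cD(x)$ of at most $\ell^C$ patterns to each reduced word $x$ of length $\rho$. Then there is no family of at least $q^{0.85d\ell}$ disjoint pairs $(r,r')$ of distinct relators, such that each $r'$ matches a pattern of $\cD(x(r))$ and a pattern of $\cD(y(r))$ which together cover at least $1.5\,d\ell$ positions.
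\end{enumerate}
\end{lem}

\begin{proof}
A random relator matches a pattern with $t$ letters with probability at most $2q^{-t}$. For a reduced word as in (a) the probability is $(1+o(1))/(2mq^{t-1})$. So (a) follows from Chernoff's bound, there being only $e^{O(\ell)}$ patterns.

Assertion (b) depends only on labels. The number $n$ of cells through $e$ is comparable to $Nq^{-b}$, and $e$ lies in at most $Cn$ windows. For a given set of windows, the number of relators concerned is binomial with mean at most $C\eps_1n$. It exceeds $\eps n$ with probability at most $(3C\eps_1/\eps)^{\eps n}$, where we may replace $n$ by its deterministic equivalent. For small $\eps_1$ this beats the number $2^{Cn}e^{O(\ell)}$ of choices.

For (c), repeated subwords are handled by Markov's inequality, since they occur in a given relator with probability $O(\ell^2q^{-\sqrt\ell/2})$. If a window of $\sigma$ has a non-empty hull $Y$, then $\sigma\cup Y$ is connected and $\Delta_0(\sigma\cup Y)\leq d\ell+4-\eta\ell$, whether or not $\sigma\in Y$. Apply Lemma~\ref{count}.

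For (d), put $n=\lceil q^{0.85d\ell}\rceil$. There are $\exp(\ell^{O(1)}q^\rho)=e^{o(n)}$ assignments $\cD$, and at most $(3N^2/n)^n\leq(3q^{1.15d\ell})^n$ families of $n$ pairs of indices. Fix both and condition on the first members of the pairs. The second members are independent, and each has the required property with probability at most $2\ell^{2C}q^{-1.5d\ell}$. The union bound tends to $0$.
\end{proof}

We will use (b) and (d) for finitely many values of the constants, depending only on $m$ and $d$. No further randomness of the presentation is needed.

\paragraph{A spectral gap.}
In the Hilbert space of square-summable functions on the cells of $X$, let $H_i$ be the subspace of functions depending only on $e_i(\sigma)$.

\begin{prop}\label{gap}
The sum of the $H_i$ is closed. Each $B$ in this sum can be written $B=\sum h_i$, with $h_i\in H_i$ depending linearly and equivariantly on $B$, and $\sum\norm{h_i}^2\leq4\norm{B}^2$.

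Moreover, in the regular representation of $G$, the average of the reduced words of length $b_i$ has norm at most $q^{-b/50}$.
\end{prop}

\begin{proof}
Fix a vertex $o$ and an arc $e$ with midpoint $x$. We neglect rounding errors of order $O(1)$. We claim that at most $q^{d\ell-1.05b+o(\ell)}$ cells $\sigma$ through $e$ have an arc, neither equal nor consecutive to $e$, whose midpoint $y$ satisfies $\dist(y,o)\leq\dist(x,o)$.

Put $\eta'=1/(20k)$. Let $Z$ be a bounded connected $\eta'$-closed complex containing $e$ and the initial segment of length $R\ell$ of $[x,o]$, or all of $[x,o]$ if it is shorter. For $R$ large, a geodesic $[y,o]$ meets $Z$, by hyperbolicity and Lemma~\ref{convex}. Let $z$ be its first vertex in $Z$ and $\gamma=[y,z]$. Then $\abs{\gamma}\leq\dist(x,z)$.

We may suppose that $\sigma$ is not a cell of $Z$. Apply~\eqref{half} to the complex $Z\cup\sigma$, with $c=\gamma$ and $E=0$, the chain $c'$ going from $y$ to $x$ along $\sigma$ and then to $z$ in $Z$. If $Y\neq\varnothing$, then
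\[
\Delta_{\eta'}(Z\cup\sigma\cup Y)-\Delta_{\eta'}(Z)\leq(d+\eta')\ell-b-(c_0-\eta')\ell\leq d\ell-1.05\,b ,
\]
and discarding the components which miss $Z$ only improves this. If $\sigma$ has at most $\ell-1.1b$ distinct edges outside $Z$, the same final bound holds for $Z\cup\sigma$. In both cases Lemma~\ref{extend} gives the required count.

There is no other case. For if $Y=\varnothing$, one of the two paths $\alpha$ from $y$ to $x$ around $\sigma$ satisfies $\alpha+\gamma\subset Z$ modulo $2$. We have $\abs{\alpha}\geq2b$, and $\alpha$ contains half of $e$. If moreover $\sigma$ has more than $\ell-1.1b$ edges outside $Z$, then all but $0.2b$ positions outside $e$ carry an edge which is not in $Z$ and is read only once. So $\abs{\gamma}\geq1.3b$, whereas $\dist(x,z)\leq\abs{\alpha+\gamma}\leq0.7b$. This contradiction proves the claim.

Let $i,i'$ be neither equal nor consecutive. Split the cells into two classes according to which of the two midpoints is closer to $o$. By the claim and Lemma~\ref{words}(a), one class contains a proportion at most $p=q^{-b/20+o(\ell)}$ of the cells through each arc of type $i$. The same holds for the other class and type $i'$. By the Cauchy--Schwarz inequality, unit vectors of $H_i$ and $H_{i'}$ have scalar product at most $2\sqrt p$.

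Let $V_i\subset H_{i-1}\cap H_i$ be the space of functions of $v_i(\sigma)$. Apply the last estimate to non-negative functions in $V_i\subset H_{i-1}$ and $V_{i+1}\subset H_{i+1}$. With Lemma~\ref{words}(a), this gives the assertion on the regular representation.

Put $H_i^\circ=H_i\ominus(V_i+V_{i+1})$. The $2k$ spaces $V_i,H_i^\circ$ span $\sum H_i$. Any two of them are orthogonal up to $o(1)$, except for the pairs $H_{i-1}^\circ,H_i^\circ$. Functions in such a pair have mean zero given $v_i$. Given $v_i$, the law of $(e_{i-1},e_i)$ is within a factor $1+o(1)$ of the uniform law on pairs without backtracking. For the latter law, the correlation between functions of the two arcs is at most $1/q\leq1/3$. So the Gram operator of our $2k$ spaces is at least $1-2/3-o(1)\geq1/4$. Let $h_i$ be the sum of the components of $B$ in $V_i$ and $H_i^\circ$.
\end{proof}

Here is how the second assertion will be used. Let $G$ act on the right on a $\sigma$-finite space $S$, preserving the measure, and let it act on $S\times(G\setminus\{1\})$ by $(x,g)u=(xu,u^{-1}gu)$. Centralizers of non-trivial elements are cyclic, so the associated unitary representation is weakly contained in the regular one. Hence
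\begin{equation}\label{tempered}
\mathbb{E}_{\abs{u}=b_i}\langle uF,F\rangle\leq q^{-b/50}\norm{F}_2^2
\qquad\text{for }F\in L^2(S\times(G\setminus\{1\})).
\end{equation}
For integrable $F\geq0$, apply this to $\sqrt F$. We get $\norm{F}_1\leq\mathbb{E}\norm{u\sqrt F-\sqrt F}_2^2\leq\mathbb{E}\norm{uF-F}_1$. So, with $s$ ranging over the generators and their inverses,
\begin{equation}\label{poincare}
\norm{F}_1\leq\ell\,\max_s\norm{sF-F}_1 .
\end{equation}

\section*{Proof of Theorem~\ref{main}}

By symmetry we may assume that the second factor has a fundamental domain of measure $1$. Suppose for the moment that $G\times G$ acts freely. Call the orbits of the second factor \emph{source vertices}, and those of the first factor \emph{target vertices}. Each $G\times G$-orbit is the product $V\times V'$ of its sets of source and target vertices. The group $G$ acts simply transitively on $V$ and on $V'$, and we write these actions on the right. Thus each orbit carries two copies of $X$, the source and the target.

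Through fundamental domains, the space of all source vertices and the space of all target vertices get a measure $\mu$. Counting over base vertices, so do the spaces of edges, arcs, windows and cells. For instance the source vertices have measure $1$ and the source cells have measure $N$. We write $\Prob$ for the normalized measure on source objects of a given kind and type.

Lying in the same orbit is a measure-preserving equivalence relation on the union of these spaces. In other words we have the \emph{mass transport principle}: a non-negative function of two objects in one orbit can be summed over either variable and integrated over the other, with the same result. We will use the von Neumann algebra of this relation~\cite{FM77}, in which the projection on a set has trace equal to its measure. All choices below are among countably many objects of one orbit, and so can be made measurably. All constants will be independent of $\Omega$.

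A \emph{map} $\psi$ assigns measurably to each source vertex a target vertex in the same orbit. A source path from $v$ with label $u$ is \emph{good} if $\psi(vu)=\psi(v)u$, and \emph{bad} otherwise. A source cell is good if its $k$ arcs are good. The \emph{defect} of $\psi$ is
\[
\beta(\psi)=\Prob(\text{an edge is bad})+\Prob(\text{a cell is bad}).
\]
Maps of defect $0$ correspond exactly to maps $\Phi$ as in the theorem, by the formula $v'=\psi(v)\Phi(v,v')$.

\begin{lem}\label{close}
Two maps $\psi,\psi'$ agree outside a set of measure $O(\ell)(\beta(\psi)+\beta(\psi'))$. A map $\psi$ is injective outside a set of measure $O(\ell)\beta(\psi)$.
\end{lem}

\begin{proof}
For the first assertion apply~\eqref{poincare} to the indicator function of $\{(v,g):g\neq1,\ \psi'(v)=\psi(v)g\}$.

The fibres of $\psi$ are finite by mass transport. For a finite set $A$, let $F_A$ be equal to $1/\#A$ on ordered pairs of distinct elements of $A$, and to $0$ elsewhere. It has total mass $(\#A-1)_+$, and adding a point to $A$ changes it by at most $3$ in $L^1$ norm. Let $F(v,g)=F_A(v,vg)$, where $A$ is the fibre containing $v$. Comparing $\psi^{-1}(v')s$ with $\psi^{-1}(v's)$ and integrating over $v'$, we get $\norm{sF-F}_1=O(\beta(\psi))$. Now $\norm{F}_1$ is the measure of the set obtained by keeping all points but one in each fibre, and~\eqref{poincare} applies.
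\end{proof}

The theorem will come from iterating the next statement. In the extension $\Omega\times[0,1]^G$ the second factor of $G\times G$ shifts the new coordinate and the first one fixes it. This attaches independent uniform variables to the target vertices.

\begin{prop}\label{halve}
For every map $\psi$ on $\Omega$ there is a map $\tilde\psi$ on $\Omega\times[0,1]^G$ with $\beta(\tilde\psi)\leq\beta(\psi)/2$.
\end{prop}

The proof takes five lemmas. Put $\beta=\beta(\psi)$, which we assume positive, and
\[
K=k^{3/2},\qquad\eps=k^{-10}.
\]
A set of source cells is \emph{negligible} if its probability is at most $C\eps\beta$, with $C$ depending only on $m$ and $d$. The constants in $O(\cdot)$, $o(\cdot)$ and ``bounded'' may depend on $k$, but never on $\psi$ or $\beta$.

\paragraph{The boundary of the filling.}
For a source arc $e$ from $v$ to $w$, let $\omega(e)=\omega(\psi(v),\psi(w))$ be the target path given by Proposition~\ref{comb} and the new variables. If $e$ is good, this is the path with the same label as $e$, because $b_i<c_0\ell/2$.

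For a source cell $\sigma$, let $T(\sigma)$ be the filling of $\sum_i\omega(e_i(\sigma))$, and let $Y(\sigma)$ be its support. Cut the polygon into $k-2$ triangles. We see that, conditionally on the point of $\Omega$, the variable $\norm{T(\sigma)}_1$ has $L^{20}$ norm at most $Ck$, with $C$ depending only on $d$. So, up to a negligible set, all bad cells belong to
\[
\Sigma=\{\sigma\text{ bad}:\ \norm{T(\sigma)}_1\leq K\text{ and the label of $\sigma$ is regular}\}.
\]
For regularity, note that a bad cell has a bad edge. So a cell with given label is bad with probability at most $2m\ell\beta$, and Lemma~\ref{words}(c) applies.

A \emph{system of lists} of size $A$ consists of a set of \emph{active} source arcs, containing all bad arcs and of probability at most $A\beta$ in each type, and of a set $J(e)$ of at most $A$ target cells for each active arc $e$. For the other arcs $J(e)=\varnothing$. Let $L(e)$ be the set of edges of $J(e)$, together with those of $\omega(e)$ if $e$ is good. For a cell or a sequence of arcs, $J$ and $L$ denote the unions over its arcs.

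\begin{lem}\label{local}
There is a system of bounded size such that, for $\sigma\in\Sigma$ outside a negligible set, all but $\ell/k$ edges in the support of $\partial T(\sigma)$ belong to $L(\sigma)$.
\end{lem}

\begin{proof}
Let $B(\sigma)$ be the sum of the chains $\omega(e)$ over the bad arcs of $\sigma$, and $B(\sigma,z)$ its coefficient on the target edge $z$. It vanishes for good cells, and differs from $\partial T(\sigma)$ by at most $k$ embedded paths of length less than $\ell$. By the girth bound, the boundary of a cell has $L^2$ norm $O(\sqrt\ell)$. So $\int\norm{B(\sigma)}_2^2\,d\Prob=O(\ell\beta)$. By mass transport, almost every column $B(\cdot,z)$ is square-summable.

The columns belong to $\sum H_i$. To see this, let $Q$ be the projection on the orthogonal complement of $\sum H_i$. Define $B_n$ like $B$, using only the arcs with $\norm{\omega(e)}_1\leq n$. Each of the $k$ summands of $B_n$ is square-integrable, so $QB_n=0$. The difference $B-B_n$ is supported on a set $\Sigma_n$ of cells with $\mu(\Sigma_n)\to0$. So the columns of $QB$ lie in the closed range of $Q1_{\Sigma_n}$, whose von Neumann dimension is at most $\mu(\Sigma_n)$. Hence $QB=0$.

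Apply Proposition~\ref{gap} to each column and transport mass back. We get
\[
B(\sigma,z)=\sum_ih_i(e_i(\sigma),z),\qquad
\int\sum_{i,z}h_i(e_i(\sigma),z)^2\,d\Prob(\sigma)=O(\ell\beta).
\]
Say that $z$ is \emph{heavy} for an arc $e$ of type $i$ if $\abs{h_i(e,z)}\geq1/k$. An arc has on average $O(\ell\beta)$ heavy edges. Since $B$ has integer values, each edge in the support of $\partial T(\sigma)$ is heavy for an arc of $\sigma$, or lies on $\omega(e)$ for a good arc $e$ of $\sigma$.

Let $p(e,z)$ be the proportion of cells $\sigma$ through $e$ such that $\sigma\in\Sigma$ and $z$ is an edge of $Y(\sigma)$. Fix $\alpha>0$. Declare $e$ active if a proportion at least $\alpha$ of the cells through it are bad. This has probability at most $2\beta/\alpha$. For active $e$, sample $M$ cells through $e$, and let $J(e)$ be the union of the $Y(\sigma)$ over the sampled cells lying in $\Sigma$. We have $\sum_zp(e,z)\leq K\ell$. So for some outcome of the sampling, the sum of $p(e,z)$ over the edges $z\notin L(e)$ with $p(e,z)\geq\alpha$ is at most $K\ell(1-\alpha)^M$.

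The integral over $\Sigma$ of the number of edges of $\partial T(\sigma)$ outside $L(\sigma)$ is then
\[
O(\alpha\ell\beta)+O\big((1-\alpha)^M\ell\beta/\alpha\big),
\]
the first term accounting for heavy edges with $p<\alpha$. Choose $\alpha$ small, then $M$ large, and use Markov's inequality.
\end{proof}

Next we show that the hull of what is listed along a window can also be listed arc by arc.

\begin{lem}\label{saturate}
Every system $J$ of bounded size, with edge sets $L$, is contained in a system $J'$ of bounded size such that, for $\sigma\in\Sigma$ outside a negligible set, $\hull(L(W))\subset J'(\sigma)$ for all windows $W$ of $\sigma$.
\end{lem}

\begin{proof}
If no arc of $W$ is active, then $L(W)$ is a path with the same label as $W$, and its hull is empty by regularity.

So fix a type of window, number its arcs $e_1,\ldots,e_j$, and fix $1\leq i_0\leq i_1\leq j$. Let $\cW$ be the set of all windows of this type, lying on a cell or not, whose first and last active arcs are $e_{i_0}$ and $e_{i_1}$. Then $\Prob(\cW)=O(\beta)$. Put $F=\hull(L(W))$, a bounded set. For any fixed $\eps'>0$, we will find bounded lists such that $F\subset J'(W)$ outside a subset of $\cW$ of probability $\eps'\beta$. Below, ``usually'' means outside a subset whose probability is an arbitrarily small multiple of $\beta$, at the cost of larger bounds on the lists.

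Write $x_s=(e_1,\ldots,e_s)$ and $y_s=(e_{s+1},\ldots,e_j)$. The set $\cW$ is defined by conditions on single arcs. So, conditionally on $\cW$, the parts $x_s$ and $y_s$ are independent given the last edge of $e_s$, and $x_s$ and $y_{s-1}$ are independent given $e_s$.

Let $i_0\leq s<i_1$. We first find bounded sets $\cK(x_s)$ and $\cK(y_s)$ of cells such that usually
\begin{equation}\label{split}
F\subset\cK(x_s)\cup\cK(y_s).
\end{equation}
Condition on $\cW$ and on the last edge of $e_s$, and write $F=F(x,y)$. Let $\cK(x)$ consist of the cells $\tau$ with $\Prob(\tau\in F\mid x)\geq\alpha$ or $\Prob(\tau\in F)\geq\alpha$. Define $\cK(y)$ likewise. Suppose that with probability at least $p$ the set $F(x,y)$ contains a cell $\tau(x,y)$ in neither list. Sample independently $M$ values of $x$ and $M$ values of $y$, forming $M^2$ pairs. The cell $\tau$ of one pair belongs to the set $F$ of another given pair with conditional probability at most $\alpha$. So the union of the $M^2$ sets $F$ has expected size at least $M^2(p-M^2\alpha)$. But it lies in the hull of the union of the $2M$ sets $L(x)$ and $L(y)$, which has at most $CM$ cells with $C$ independent of $M$. Given $p$, this is absurd if we take $M$ large and then $\alpha$ small. This proves~\eqref{split}. Taking the union over the $q$ possible last edges of $e_s$, we make $\cK(y_s)$ depend on $y_s$ alone.

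The arcs after $e_{i_1}$ are inactive, so they contribute to $L(W)$ just a path with their own label. By Lemma~\ref{generic}, usually $F\subset\cK(x_{i_1})$ for some bounded set $\cK(x_{i_1})$. Symmetrically, usually $F\subset\cK(y_{i_0-1})$.

Now let $\tau\in F$, and take the least $s\in[i_0,i_1]$ with $\tau\in\cK(x_s)$. Then also $\tau\in\cK(y_{s-1})$. Add to the list of $e_s$ all cells which belong to $\cK(x_s)$ with probability at least $\alpha'$, given $\cW$ and $e_s$. By conditional independence, some cell of $\cK(x_s)\cap\cK(y_{s-1})$ is missed with conditional probability $O(\alpha')$. So usually $F\subset J'(W)$.

We must still keep the probability of active arcs of order $\beta$. The arcs $e_{i_0}$ and $e_{i_1}$ are active already. For $i_0<s<i_1$, let $p^-(e)$ and $p^+(e)$ be the probabilities that $e_{i_0}$, respectively $e_{i_1}$, is active in a uniform window with $e_s=e$. Both have integral $O(\beta)$. Activate $e$ and make the addition to its list only if $p^-(e)\geq\alpha'$. These arcs have probability $O(\beta/\alpha')$, and the windows we lose have probability at most $\alpha'\int p^+=O(\alpha'\beta)$.

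Finally we pass from windows to cells. Let $\eps_2>0$, and let $\eps_1$ correspond to it in Lemma~\ref{words}(b). The active arcs $e_{i_0}$ for which more than a proportion $\eps_1$ of the windows fail have probability at most $\eps'\beta/\eps_1$. So the cells with a failing window have probability $O(\eps_2\beta+\eps'\beta/\eps_1)$. Choose $\eps_2$ small, then $\eps'$, and take the union of the lists over all types and all $i_0,i_1$.
\end{proof}

Start with the system of Lemma~\ref{local} and apply Lemma~\ref{saturate} $\lceil K/\eps\rceil$ times. For $\sigma\in\Sigma$, the set $Y(\sigma)\cap J(\sigma)$ increases in at most $K$ of the steps. So there is a step at which it increases only for a negligible set of $\sigma$. We fix from now on the system $J$ preceding this step, and put $Y_0(\sigma)=Y(\sigma)\setminus J(\sigma)$. Outside a negligible set, the conclusion of Lemma~\ref{local} holds and, by~\eqref{outside},
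\begin{equation}\label{windows}
\Delta(Y_0(\sigma)/L(W))\geq0\qquad\text{for all windows $W$ of $\sigma$.}
\end{equation}

\paragraph{Finding a partner for each cell.}
So far $Y_0(\sigma)$ might be empty. Let $\cP$ be the set of target cells which either belong to $Y(\sigma)$ for more than $K/\eps$ cells $\sigma\in\Sigma$, or run along $L(e)$ at more than $b+\ell/k^2$ positions for some active arc $e$. In particular $\cP$ contains all listed cells.

\begin{lem}\label{hall}
The set $\Sigma_0$ of cells $\sigma\in\Sigma$ with $Y(\sigma)\subset\cP$ is negligible.
\end{lem}

\begin{proof}
By mass transport, the cells of the first kind in $\cP$ have measure at most $\eps\beta N$. A cell is determined by its label and the edge at one position. So by Lemma~\ref{words}(a), applied to the patterns printed by $L(e)$, an active arc accounts for at most $\ell^{O(1)}Nq^{-b-\ell/k^2}$ cells of the second kind. Active arcs have measure $O(\beta q^b)$. Hence $\mu(\cP)\leq(\eps+o(1))\beta N$.

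Define a chain map $S$ from the target to the source. Send a vertex to one of its preimages under $\psi$ if there is one, and to any source vertex of the orbit otherwise. Send edges to geodesics and cells to fillings. Let $\pi(v)$ be a geodesic from $v$ to $S\psi(v)$. For an arc $e$ from $v$ to $w$, let $h(e)$ be the filling of $\pi(v)+S\omega(e)-\pi(w)-e$. By uniqueness of fillings,
\begin{equation}\label{homotopy}
\sigma=S\,T(\sigma)-\sum_ih(e_i(\sigma)).
\end{equation}
We have $h(e)=0$ if all edges of $e$ are good and all its vertices are fixed by $S\psi$. By Lemma~\ref{close}, the set $\cE$ of the other arcs has measure $O(\ell^2\beta q^b)=o(\beta N)$.

By~\eqref{homotopy}, the identity matrix on $\Sigma_0$ factors through $\cP\sqcup\cE$ as a product of two measurable matrices with finitely supported rows. Exhaust $\Sigma_0$ by subsets on which all rows involved have uniformly bounded entries, and are supported on the graphs of finitely many partial bijections of the equivalence relation. On such a subset the factorization takes place in the von Neumann algebra, and we can compare dimensions. In the limit we get $\mu(\Sigma_0)\leq\mu(\cP)+\mu(\cE)\leq2\eps\beta N$.
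\end{proof}

Discard all negligible sets met so far. For each remaining $\sigma\in\Sigma$ choose a \emph{partner} $\sigma'\in Y(\sigma)\setminus\cP$. It belongs to $Y_0=Y_0(\sigma)$.

We now use $d<1/2$ to show that $\sigma'$ lies almost entirely on $L(\sigma)$. Call an edge \emph{simple} if it is read exactly once by the cells of $Y_0$, and let $\ell\abs{Y_0}-\nu$ be the number of simple edges. Then $Y_0$ has at most $\nu/2$ other edges. A simple edge lies on a cell of $J(\sigma)$ or in the support of $\partial T(\sigma)$. So, with at most $\ell/k$ exceptions, it belongs to $L(\sigma)$, hence to $L(W)$ for at least $j$ of the $k$ windows. Averaging~\eqref{windows} over the windows gives
\[
(1-d-\eta)\,\ell\abs{Y_0}\leq\Big(1-\frac jk\Big)\big(\ell\abs{Y_0}-\nu\big)+\frac\ell k+\frac\nu2 .
\]
Recall~\eqref{dioph}, $\eta=k^{-2}$ and $\abs{Y_0}\leq k^{3/2}$. We obtain
\[
\Big(\frac12-d\Big)\,\nu\leq\frac{3\ell}{\sqrt k}.
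\]

Let $I_i$ be the set of positions at which $\sigma'$ runs along $L(e_i(\sigma))$. It contains at most $b+\ell/k^2$ positions with a simple edge. For active arcs this is because $\sigma'\notin\cP$, and for the others because $L(e_i)$ has $b_i$ edges. Together the $I_i$ contain at least $\ell-\nu-\ell/k$ such positions. So for every set $\Theta$ of indices,
\begin{equation}\label{spread}
\#\bigcup_{i\in\Theta}I_i\geq b\,\#\Theta-\kappa\ell,\qquad\text{where }\kappa=\frac{3/c_0+2}{\sqrt k}.
\end{equation}
We take $k$ so large that $\kappa\leq d/100$. Put $a=\lceil2\kappa k\rceil$. By~\eqref{spread}, among any $a$ indices there is one with $\#I_i\geq b/3$.

\begin{lem}\label{label}
Outside a negligible set, $\sigma'$ has the same label as $\sigma$.
\end{lem}

\begin{proof}
Fix a source vertex $v$ and a point $t\in\mathbb{Z}/\ell$. There is one cell of each label having $v$ at the point $t$. Consider those whose partner is defined and has a different label. We claim that there are at most $q^{0.9d\ell}$ of them.

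Let $r\neq r'$ be the labels of such a cell and of its partner. As $v$ and $t$ are fixed, the word $x(r)$ determines the arcs of $\sigma$ contained in it, hence their sets $L$, hence polynomially many patterns printed by their union. The same holds for $y(r)$. This defines an assignment $\cD$ as in Lemma~\ref{words}(d). By~\eqref{spread}, $r'$ matches two of these patterns, covering at least $2\rho-4b-\kappa\ell-O(1)\geq1.5\,d\ell$ positions.

Moreover $\sigma'$ has an edge in $L(e)$ for one of the first $a$ arcs of $\sigma$ after $v$. As $r$ varies, there are at most $\ell^{O(1)}q^{4\kappa\ell}$ possible such edges. A target cell is the partner of at most $K/\eps$ cells. So each $r'$ arises from at most $\ell^{O(1)}q^{4\kappa\ell}$ labels $r$. If the claim failed, we could greedily extract at least $q^{0.85d\ell}$ disjoint pairs $(r,r')$, contradicting Lemma~\ref{words}(d).

Every bad cell passes through the origin of a bad edge, and these vertices have measure at most $2m\beta$. So the cells in question have probability $O(\ell\beta q^{-0.1d\ell})$.
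\end{proof}

For a good cell $\sigma$, define its partner $\sigma'$ as the cell with the same label and with marked vertices $\psi(v_i(\sigma))$.

\begin{lem}\label{align}
There are sets $\cB(v)\ni\psi(v)$ of target vertices, of polynomial size and with $\int(\#\cB(v)-1)\,d\mu\leq\ell^{O(1)}\beta$, such that outside a negligible set of cells $v_i(\sigma')\in\cB(v_i(\sigma))$ for all $i$.
\end{lem}

\begin{proof}
Only bad cells matter. Suppose that $\sigma$ and $\sigma'$ have the same label $r$, and that $\#I_s\geq b/3$. We claim that, outside a negligible set, the arc $e_s(\sigma')$ has an edge in $L(e_s(\sigma))$.

If $e=e_s(\sigma)$ is inactive, then $\sigma'$ and $\omega(e)$ share a path of length $\lceil\sqrt\ell\,\rceil$, because $I_s$ has boundedly many intervals. As $r$ is regular, we even get $e_s(\sigma')=\omega(e)$. If $e$ is active and the claim fails, then $r$ matches both the label of $e$ and, at $b/3$ other positions, a pattern printed by $L(e)$. By Lemma~\ref{words}(a) this holds for a proportion $o(1)$ of the cells through $e$. This proves the claim.

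Let $x$ be a reduced path made of $a$ arcs of consecutive types, ending at $v$. If none of them is active put $\cB(x)=\{\psi(v)\}$. Otherwise let $\cB(x)$ be the set of vertices reached from an endpoint of an edge of $L(x)$ by reading a suffix of the label of $x$. It has size $O(\ell^2)$. Define $\cB(y)$ symmetrically for paths $y$ starting at $v$. By the claim, $v_i(\sigma')\in\cB(x)\cap\cB(y)$, where $x$ and $y$ are the $a$ arcs of $\sigma$ before and after $v_i(\sigma)$.

Let $\cB(v)$ consist of $\psi(v)$ and of the vertices which belong to $\cB(x)$ for a proportion at least $\ell^{-3}$ of the paths $x$ of some type ending at $v$. The bounds on its size follow, since $x$ has an active arc with probability $O(\beta)$. If $v_i(\sigma')\notin\cB(v)$, where $v=v_i(\sigma)$, then $y$ has an active arc and $\cB(x)$ meets $\cB(y)\setminus\cB(v)$. The path $xy$ has length at most $d\ell/2$. So by Lemma~\ref{words}(a) this has probability $O(\beta)\,O(\ell^2\ell^{-3})=o(\beta)$.
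\end{proof}

\paragraph{Correcting the map.}
We can now finish the proof of Proposition~\ref{halve}. A \emph{lift} of the source path from $v$ with label $u$ is a vertex $v'\in\cB(v)$ with $v'u\in\cB(vu)$. The set
\[
\{(v,v',g):\ g\neq1,\ v'\in\cB(v),\ v'g\in\cB(v)\}
\]
has measure at most $\ell^{O(1)}\beta$. Apply~\eqref{tempered} to its indicator function, with $G$ acting diagonally on the pairs $(v,v')$. We find that an arc has two distinct lifts with probability $o(\beta)$. Let $\varphi(v,u)$ be the lift when it exists and is unique.

By Lemmas~\ref{label} and~\ref{align}, outside a negligible set of cells, all arcs of $\sigma$ have a unique lift, given by the marked vertices of $\sigma'$. We have discarded a number of negligible sets which does not depend on $k$. So Lemma~\ref{words}(a) gives the following, with $p=C\eps\beta$ and $C$ independent of $k$. Let $v$ be random, and let $u,u'$ be uniform reduced words of lengths $b_{i-1},b_i$ with distinct first letters. Then $\varphi(v,u)$ and $\varphi(v,u')$ are defined and equal, except with probability $p$.

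Given two independent words of length $b_0$, compare both with a random word of length $b_1$ starting with a letter different from theirs. Their values of $\varphi$ agree except with probability $2p$. Let $\tilde\psi(v)$ be a most frequent value of $\varphi(v,u)$ for $\abs{u}=b_0$, or $\psi(v)$ if there is none. Going around the indices, we get $\varphi(v,u)=\tilde\psi(v)$ for $\abs{u}=b_i$, except with probability $(k+2)p$.

A path is good for $\tilde\psi$ as soon as $\varphi(v,u)=\tilde\psi(v)$ and $\varphi(vu,u^{-1})=\tilde\psi(vu)$. So an arc of any type is bad with probability $O(kp)$, and a cell with probability $O(k^2p)$, where these constants are absolute. A path of length $b_1$ is an edge followed by a path of length $b_0$, so an edge is bad with probability $O(kp)$. Thus $\beta(\tilde\psi)\leq C'k^{-8}\beta\leq\beta/2$ for large $k$. This proves Proposition~\ref{halve}.\qed

\bigskip

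To prove Theorem~\ref{main}, let $\Omega$ be arbitrary. Multiply it by a Bernoulli shift $[0,1]^G$ for each factor, which makes the action essentially free. Start with any map $\psi_0$ and apply Proposition~\ref{halve} repeatedly. We get maps $\psi_n$ with $\beta(\psi_n)\leq2^{1-n}$, all defined on $\Omega\times\Xi$, where $\Xi$ is a countable product of Bernoulli shifts. By Lemma~\ref{close} and the Borel--Cantelli lemma, $\psi_n(v)$ is eventually constant for almost every $v$. The limit has defect $0$, and so gives an equivariant $\Phi\colon\Omega\times\Xi\to G$.

By Lemma~\ref{close} again, a map of defect $0$ is unique. In particular the two pull-backs of $\Phi$ to $\Omega\times\Xi\times\Xi$ agree. So $\Phi$ does not depend on the coordinate in $\Xi$, and it is unique on $\Omega$.\qed

\section*{Superrigidity, lattices and actions}

We use the following result, which is proved in~\cite[Section~2]{BFS13} by extending the method of~\cite{Fur99}. Let $G$ be taut, and let $\Lambda$ be a unimodular, second countable, locally compact group, measure equivalent to $G$ through a coupling $\Omega$. Then there are a continuous homomorphism $\pi\colon\Lambda\to G$, with compact kernel and image of finite index, and a measurable map $\Phi\colon\Omega\to G$ with $\Phi((g,\lambda)x)=g\,\Phi(x)\,\pi(\lambda)^{-1}$. Together with Theorem~\ref{main}, this gives Corollary~\ref{corme}.

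\paragraph{Hidden symmetries.}
We prove Corollary~\ref{corcomm}. Let $H<G$ have finite index and let $f\colon H\to G$ be an injective homomorphism. Let $\Omega$ be the quotient of $G\times G$ by the graph of $f$, with the counting measure. Both factors act freely, the second with finitely many orbits. The image $g$ of the trivial coset under $\Phi$ satisfies $g=hgf(h)^{-1}$. So $f(h)=g^{-1}hg$ for all $h\in H$.

A group $\Lambda$ containing $G$ as a lattice is unimodular and measure equivalent to $G$. Let $K$ be the compact kernel of $\pi\colon\Lambda\to G$. The group $K\cap G$ is finite, hence trivial. So the restriction of $\pi$ to $G$ is injective, hence a conjugation, and $\Lambda=K\rtimes G$.

Apply this to the automorphism group of a locally finite Cayley graph. The orbits of $K$ on vertices are finite and are permuted by $G$. The stabilizer in $G$ of such an orbit acts simply transitively on it, so it is finite, hence trivial. Thus $K$ fixes every vertex.\qed

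\paragraph{Actions on probability spaces.}
We prove Corollary~\ref{corw}. By the theorem of Popa and Vaes~\cite{PV14}, for any free ergodic probability-measure-preserving action of a non-elementary hyperbolic group, $L^\infty(S)$ is the only Cartan subalgebra of $L^\infty(S)\rtimes G$ up to unitary conjugacy. So our two actions are orbit equivalent~\cite{FM77}. This gives a coupling $\Omega$ with fundamental domains of measure $1$, such that the two actions are $G\curvearrowright\Omega/\Lambda$ and $\Lambda\curvearrowright\Omega/G$.

Take $\pi$ and $\Phi$ as above. Then $\Phi$ induces an equivariant map from $S$ to the finite set $G/\pi(\Lambda)$. Finite-index subgroups are ergodic, so $\pi$ is onto. The set $\Phi^{-1}(1)$ is a fundamental domain for $G$, and it meets each $\Lambda$-orbit in $\#\ker\pi$ points. Comparing measures shows that $\pi$ is injective. So $\Phi^{-1}(1)$ is a common fundamental domain, on which both actions are given by the elements $(\pi(\lambda),\lambda)$. They are therefore conjugate.\qed

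\begin{thebibliography}{MSSW23}
\small

\bibitem[Ago13]{Ago13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

\bibitem[Ash22]{Ash22} C.~J.~Ashcroft, \emph{Random groups do not have Property (T) at densities below 1/4}, arXiv:2206.14616.

\bibitem[BFS13]{BFS13} U.~Bader, A.~Furman, R.~Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013).

\bibitem[DGP11]{DGP11} F.~Dahmani, V.~Guirardel, P.~Przytycki, \emph{Random groups do not split}, Math. Ann. 349 (2011).

\bibitem[FM77]{FM77} J.~Feldman, C.~C.~Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras I, II}, Trans. Amer. Math. Soc. 234 (1977).

\bibitem[Fur99]{Fur99} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999).

\bibitem[Gro93]{Gro93} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

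\bibitem[GM21]{GM21} D.~Gruber, J.~M.~Mackay, \emph{Random triangular Burnside groups}, Israel J. Math. 244 (2021).

\bibitem[GH21]{GH21} V.~Guirardel, C.~Horbez, \emph{Measure equivalence rigidity of $\mathrm{Out}(F_N)$}, arXiv:2103.03696.

\bibitem[Hru93]{Hru93} E.~Hrushovski, \emph{A new strongly minimal set}, Ann. Pure Appl. Logic 62 (1993).

\bibitem[Kap26]{Kap26} I.~Kapovich, \emph{Small cancellation stability and isomorphism rigidity for generic finitely presented groups}, arXiv:2608.17238.

\bibitem[KSS06]{KSS06} I.~Kapovich, P.~Schupp, V.~Shpilrain, \emph{Generic properties of Whitehead's algorithm and isomorphism rigidity of random one-relator groups}, Pacific J. Math. 223 (2006).

\bibitem[Kid10]{Kid10} Y.~Kida, \emph{Measure equivalence rigidity of the mapping class group}, Ann. of Math. 171 (2010).

\bibitem[Laz23]{Laz23} N.~Lazarovich, \emph{Finite index rigidity of hyperbolic groups}, arXiv:2302.04484.

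\bibitem[MSSW23]{MSSW23} A.~Margolis, S.~Shepherd, E.~Stark, D.~Woodhouse, \emph{Graphically discrete groups and rigidity}, arXiv:2303.04843.

\bibitem[Min01]{Min01} I.~Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).

\bibitem[Odr21]{Odr21} T.~Odrzyg\'o\'zd\'z, \emph{Nonplanar isoperimetric inequality for random groups}, arXiv:2104.13903.

\bibitem[Oll04]{Oll04} Y.~Ollivier, \emph{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004).

\bibitem[Oll07]{Oll07} Y.~Ollivier, \emph{Some small cancellation properties of random groups}, Internat. J. Algebra Comput. 17 (2007).

\bibitem[OW11]{OW11} Y.~Ollivier, D.~T.~Wise, \emph{Cubulating random groups at density less than 1/6}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[Opp26]{Opp26} I.~Oppenheim, \emph{The property (T) threshold for random groups and Banach fixed point properties}, arXiv:2609.21255.

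\bibitem[PV14]{PV14} S.~Popa, S.~Vaes, \emph{Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).

\bibitem[SS88]{SS88} S.~Shelah, J.~Spencer, \emph{Zero-one laws for sparse random graphs}, J. Amer. Math. Soc. 1 (1988).

\bibitem[Tsa24]{Tsa24} T.-H.~Tsai, \emph{Parallel geodesics and minimal stable length of random groups}, arXiv:2410.07859.

\end{thebibliography}

\end{document}
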